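# Smoothness of the hairs of neutral quadratic hedgehogs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every hedgehog of a quadratic polynomial with an irrationally neutral fixed point is a union of arcs that are $C^\infty$ away from their ends. No arithmetic condition is imposed. In the Cremer case, a hedgehog without the ends of these arcs has Hausdorff dimension one, and the Julia set is never conformally removable. The proof transports almost invariant disks from an attracting polynomial by a QC Thurston equivalence that depends holomorphically on the multiplier.

## Prologue

Holomorphic Dynamics has two classical sources of invariant sets made of uncountably many curves. The first is the Exponential Family, whose escaping points lie on curves called hairs. Viana [Vi88] proved that these hairs are $C^\infty$. Karpińska [Ka99] found that, without their endpoints, they can form a set of dimension one inside a Julia set of dimension two.

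The second source is a neutral fixed point that cannot be linearized. Pérez-Marco [PM97] showed that such a point lies in non-trivial invariant continua, which he named hedgehogs. Renormalization suggests that the two pictures should agree, because the change of variables at a near-parabolic level resembles a logarithm.

For the Neutral Family
$$f=f_\theta\colon z\mapsto \lambda z+z^2,\qquad \lambda=e^{2\pi i\theta},$$
the topological half of this analogy is understood: hedgehogs consist of arcs. However, each arc is the limit of infinitely many changes of variables, and every near-parabolic one can bend curves by a definite amount. In this paper we show that the arcs are nevertheless smooth.

## 1. Introduction

### 1.1. Hedgehogs and their hairs

Let $\theta$ be real and irrational. Denote by $J$ the Julia set of $f$ and by $Z$ its Siegel disk, which is empty in the Cremer case.

By a *hedgehog* we mean a compact connected set $K\ne\{0\}$ that contains $0$, satisfies $f(K)\subset K$, and does not contain the critical point. This includes the continua of [PM97], which exist in every small closed disk about $0$.

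**Theorem A (Smoothness of hairs).** *For every irrational $\theta$ and every hedgehog $K$ of $f_\theta$, there is a continuous map $\vartheta\colon K\setminus\{0\}\to\mathbb R/\mathbb Z$ with $\vartheta\circ f=\vartheta+\theta$ such that:*

1. *every non-empty fiber of $\vartheta$, together with $0$, is an arc with one end at $0$, called a* hair*;*
2. *every hair is a $C^\infty$ submanifold of $\mathbb C$ away from its two ends.*

The new assertion is (2). To our knowledge, it was not known for any Cremer polynomial that its hedgehogs contain a $C^1$ arc.

### 1.2. Applications

Let $K^\circ$ be the union of the hairs of $K$ with their ends removed.

**Theorem B (Dimension of hairs).** *The set $K^\circ\cap J$ has Hausdorff dimension at most one. In the Cremer case, $\dim_H K^\circ=1$.*

A compact set is *conformally removable* if every homeomorphism of the sphere that is conformal off the set is Möbius.

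**Theorem C (Non-removability).** *If $f_\theta$ has a hedgehog not contained in $\overline Z$, then $J$ is not conformally removable. In particular, this holds whenever $0$ is a Cremer point.*

**Remark 1.1 (Scope).** The Mother Hedgehog of [DLy22] contains the critical point, so it is not a hedgehog in our sense. Our theorems apply to all its invariant subcontinua that contain $0$ and avoid the critical point. We make no claim about its other points.

### 1.3. Historical remarks

**1.3.1. General germs.** Biswas constructed special germs whose hedgehogs contain smooth combs [Bi05], and others whose hedgehogs have positive area [Bi16]. These constructions give no information about a prescribed polynomial.

**1.3.2. High type.** Using the Inou–Shishikura class, Cheraghi [Che25] described the topology of the postcritical set for rotation numbers of high type. Cheraghi, DeZotti and Yang [CDY] proved that this set has dimension two for non-Herman numbers of high type. For special arithmetic subclasses, they showed that the dimension drops to one when the endpoints are removed. Following the heights of points along a tower, as we do in §6, is a method from these papers.

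**1.3.3. All rotation numbers.** Dudko and Lyubich [DLy22] introduced almost invariant pseudo-Siegel disks, and these imply that the Mother Hedgehog is a bouquet of arcs. The arc that ends at the critical value is a quasiarc; see [DLL26, §4]. Lim [Lim26] proved that the postcritical set has zero area.

Our construction resembles the *QC Thurston equivalence* of Dudko, Lim and Lyubich [DLL26]. Where no conjugacy is available, they use a quasiconformal map that respects the critical orbit and the almost invariant disks, and they spread it by the dynamics. They compare towers with the same combinatorics. We compare a neutral map with an attracting one, for a finite time. We use none of their theorems.

**1.3.4. Removability.** Kahn [Kah98] proved removability for quadratic Julia sets of Yoccoz type. Sets of positive area are never removable, but Theorem C needs no information on area. Its last step is the classical shear along a Cantor set of curves [Ge60].

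## 2. Outline, notations, and conventions

### 2.1. Summary of the main steps

In §3 we show that the first $N$ points of the critical orbit move holomorphically until $\theta$ is about $N^{-2}$ below the real axis. This yields a QC Thurston equivalence with an attracting map.

In §4 we use it to construct, for each convergent $p/q$, a *chart* in which $f$ is nearly a rotation for $q$ iterates. In §5 we compute the transition between consecutive charts at a near-parabolic level.

In §6 we follow two points of one hair through the charts. The outer point forces the inner one onto the axis of a parabolic petal, where the transition bends curves very little. The theorems are deduced in §7.

### 2.2. Notation and conventions

- $z_0=-\lambda/2$ is the critical point, and $z_j=f^j(z_0)$.
- The *depth* of $w$ is $\operatorname{dep}w=-\log|w|$, and $\mathbb D_s=\{\operatorname{dep}w>s\}$.
- $p/q$ is a reduced fraction and $t=1/q$. We always take $q$ large compared with the constants already chosen.
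- Constants in $O(\cdot)$, $\lesssim$, $\asymp$ do not depend on $\theta$ or $q$. Hyperbolic metrics have curvature $-1$.

Besides the Koebe theorems, we use the following standard facts.

- A holomorphic motion over a half-plane extends to a holomorphic motion of $\mathbb C$ [Sł91]. Its dilatation is bounded in terms of the hyperbolic distance to the base point, and its Beltrami coefficient is holomorphic in the parameter.
- Normalized solutions of the Beltrami equation depend holomorphically on the coefficient [AB60].
- Quasiconformal maps of $\mathbb C$ are quasisymmetric. Those of $\mathbb D$ are quasi-isometries and send geodesics near geodesics. A quasiconformal self-map of a finitely punctured hyperbolic plane domain that is isotopic to the identity moves points a bounded hyperbolic distance. All these bounds depend only on the dilatation.
- A quadratic polynomial has at most one non-repelling cycle in $\mathbb C$ and no wandering Fatou component [Mil].

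**Lemma 2.1.** *Let $k$ be holomorphic on $\mathbb D_s$ with $|\operatorname{Re}k|\le\varepsilon$. Then $|wk'(w)|\le 2\varepsilon/(\operatorname{dep}w-s)$. The map $we^{k(w)}$ is univalent on $\mathbb D_{s+10\varepsilon}$, and the image of this disk contains $\mathbb D_{s+11\varepsilon}$.*

*Proof.* The inequality is the Schwarz Lemma in the coordinate $\log w$. In that coordinate, the map has derivative within $1/5$ of $1$ on a half-plane and commutes with translation by $2\pi i$. The rest follows. ∎

## 3. The motion of the critical orbit

In this section and in most of the next two, $\theta$ is complex. Moving orbits across the real axis is an idea of Buff and Chéritat [BC04], who moved periodic orbits over distances of order $N^{-3}$. We need the exponent $2$, which we obtain from a commutator argument of Zassenhaus–Margulis type.

**Proposition 3.1.** *There is $c_0>0$ such that, for every $N\ge1$, the points $0,z_0,\dots,z_N$ are distinct whenever $\operatorname{Im}\theta>-c_0/N^2$.*

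*Proof.* If two of the points coincide, then $f$ has at most $N$ postcritical points in $\mathbb C$, and $0$ is repelling. We must show that $\log|\lambda|\gtrsim N^{-2}$, and we may assume $|\lambda|<2$. Then $f$ is conjugate to neither $z^2$ nor $z^2-2$, so its orbifold is hyperbolic [Mil, §19].

Let $\pi\colon\mathbb D\to\mathbb C$ be the universal orbifold covering with $\pi(0)=0$, and let $\Gamma$ be its deck group. The quotient has area at most $2\pi N$, and the stabilizer of $0$ lies in $\{\pm\mathrm{id}\}$. The inverse of $f$ lifts to a holomorphic map $g\colon\mathbb D\to\mathbb D$ with $f\pi g=\pi$ and $g(0)=0$. Either $g'(0)$ or its square equals $1/\lambda$.

Fix a small $\eta$, then a large $L$, and suppose that $\log|\lambda|\le(LN)^{-2}$. By Dirichlet's theorem, some iterate $G=g^j$ with $1\le j\le LN$ has $|G'(0)-1|\le 8/(LN)$. The function $k=1-G(w)/w$ has positive real part, so $|k|^{1/2}\le\sqrt2\operatorname{Re}\sqrt k$. Hence the mean of $|k|^{1/2}$ on every circle about $0$ is $O((LN)^{-1/2})$.

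The half-annulus
$$\{\operatorname{Im}w>0,\ \ 1/(20N)<\operatorname{dep}w<1/(10N)\}$$
has hyperbolic area between $9\pi N$ and $10\pi N$. Call one of its points $w$ *good* if $|k|\le\eta/N$ on the hyperbolic ball $B(w,3)$. Then $G$ moves the points of this ball a distance $O(\eta)$.

Since $|k|^{1/2}$ is subharmonic, the good points have area greater than $2\pi N$ when $L$ is large. So there are distinct good points $w$ and $\gamma_1w$ with $\gamma_1\in\Gamma$. Both lie in the upper half-disk, so $\gamma_1(0)\ne0$. Write $\|\gamma\|$ for the maximal displacement of $\gamma$ on $B(w,1)$.

**Claim.** *Suppose that $\gamma\in\Gamma$, $\gamma(0)\ne0$, and $\tilde G=\gamma^{-1}G\gamma$ moves the points of $B(w,2)$ by $O(\eta)$. Then $\gamma G=G\gamma\gamma'$ for some $\gamma'\in\Gamma\setminus\{\mathrm{id}\}$ with $\|\gamma'\|=O(\eta)$.*

Indeed, $G$ and $\tilde G$ have inverses close to the identity on $B(w,3/2)$, and $\pi G^{-1}=f^j\pi=\pi\tilde G^{-1}$ there. Hence $\gamma'=\tilde G^{-1}G$ belongs to $\Gamma$, and $G=\tilde G\gamma'$ on all of $\mathbb D$. If $\gamma'=\mathrm{id}$, then $G$ fixes both $0$ and $\gamma(0)$, which contradicts $|G'(0)|<1$.

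Apply the Claim to $\gamma_1$. It follows that a non-trivial $\gamma_0\in\Gamma$ with minimal $\|\gamma_0\|$ has $\|\gamma_0\|=O(\eta)$. In particular $\gamma_0\ne-\mathrm{id}$, so the Claim applies to $\gamma_0$ too, and gives an element $\gamma'$.

In a disk coordinate centered at $w$, write $G=\mathrm{id}+a$ and $\gamma_0=\mathrm{id}+b$. On $B(w,2)$ we have $a=O(\eta)$ and $b=O(\|\gamma_0\|)$ in the $C^1$ norm. Therefore, on $B(w,1)$,
$$\gamma_0G-G\gamma_0=(b\circ G-b)-(a\circ\gamma_0-a)=O(\eta\|\gamma_0\|).$$
Since $G\gamma_0$ is bi-Lipschitz near this ball, $\|\gamma'\|=O(\eta\|\gamma_0\|)$. This contradicts minimality. ∎

Set $\theta_0=p/q+i/q^2$, with map $f_0$ and multiplier $\lambda_0$, and let
$$R=\{|\theta-p/q|<2/q^2,\ \ \operatorname{Im}\theta>-c_0/(32q^2)\}.$$

**Corollary 3.2 (QC Thurston equivalence).** *For $\theta\in R$ there are uniformly quasiconformal maps $H=H^0,H^1,\dots,H^q$ of $\mathbb C$, holomorphic in $\theta$, with $f^jH^j=Hf_0^j$. They fix $0$, send $z_i(\theta_0)$ to $z_i(\theta)$ for $i\le3q$, and are isotopic relative to these points.*

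*Proof.* By Proposition 3.1, the set $\{0,z_0,\dots,z_{4q}\}$ moves holomorphically over the half-plane $\operatorname{Im}\theta>-c_0/(16q^2)$. In this half-plane, $R$ lies within bounded distance of $\theta_0$. Extend the motion to a motion $H$ of $\mathbb C$, and define
$$H^{j+1}=z_0(\theta)+\sqrt{H^j\circ f_0-z_1(\theta)},$$
with the branch that gives the identity at $\theta_0$. Each $H^j$ is a holomorphic motion that follows $0,z_0,\dots,z_{4q-j}$. A path from $\theta_0$ to $\theta$ provides the isotopies. ∎

## 4. Charts

In this section we transport the linearization disk of $f_0$ to $f_\theta$. The result is an almost invariant disk that nearly reaches the critical point. We also show that such a disk is essentially unique.

**Definition 4.1.** Let $|\theta-p/q|<2/q^2$. A *chart of level $p/q$* is a univalent map $\psi\colon\mathbb D\to\mathbb C$ with $\psi(0)=0$ that satisfies the following for a uniform constant $A$.

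- **(C1)** For $0\le j\le q$ and $w\in\mathbb D_{At}$, we have $f^j\psi(w)=\psi(\lambda^jwe^{\eta_j(w)})$, where $\eta_j$ is holomorphic, $\eta_j(0)=0$ and $|\eta_j|\le At$.
- **(C2)** There is $w_*$ with $t/A\le\operatorname{dep}w_*\le At$ and $|z_0-\psi(w_*)|\le At|\psi'(w_*)|$.

The numbers $\lambda^j$, $0\le j<q$, are within $O(t)$ of the $q$-th roots of unity. So by (C1), the first $q$ iterates of a point are $O(t)$-dense along its circle, in the coordinate $\log w$. By Lemma 2.1, $f$ is injective on $\psi(\mathbb D_{11At})$.

### 4.1. Existence

**Theorem 4.2.** *For $\theta\in R$ there is a chart $\psi_\theta(w)$ that is holomorphic in $(\theta,w)$. At $\theta=p/q$, for each fixed $a>A$, the maximum of $|\eta_q|$ on $\partial\mathbb D_{at}$ is $\gtrsim_a t$.*

*Proof.* Let $\psi_0\colon\mathbb D\to\mathbb C$ be the maximal linearizing map of $f_0$, normalized so that it extends continuously with $\psi_0(1)=z_0$ [Mil, §8]. Thus $z_j(\theta_0)=\psi_0(\lambda_0^j)$, where $\lambda_0^j$ has argument $2\pi jp/q$ and depth $2\pi jt^2$.

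Put $\Theta=H\psi_0$ and $V=\Theta(\mathbb D)$. Let $\varrho\colon(V,0)\to(\mathbb D,0)$ be a Riemann map. Then $\varrho\Theta$ is a uniformly quasiconformal self-map of $\mathbb D$. The constants $a_1,a_2,\dots$ below are chosen large, in this order.

**Claim 1.** *For $j\le q$, the map $f^j$ is injective on $V_1=\Theta(\overline{\mathbb D}_{a_1t})$. There $f^j\Theta(w)=\Theta(w_j)$, with $w_j$ at bounded hyperbolic distance from $\lambda_0^jw$.*

Let $X=\mathbb C\setminus\{z_0,\dots,z_{3q}\}$ in the plane of $f_0$. Every $w$ of depth $20t$ is at bounded hyperbolic distance from two points $\lambda_0^i,\lambda_0^{i+q}$ with $q\le i<2q$. Compare $X$ with the plane punctured at their images. By Koebe, the hyperbolic densities satisfy $\psi_0^*\rho_X\gtrsim\rho_{\mathbb D}$ on $\partial\mathbb D_{20t}$. By the Ahlfors maximum principle, this holds on all of $\mathbb D_{20t}$.

The map $k_j=(H^j)^{-1}H$ moves points of $X$ a bounded distance. So if $a_1$ is large, $\psi_0^{-1}k_j\psi_0$ is defined on $\overline{\mathbb D}_{a_1t}$ and moves points a bounded distance in $\mathbb D$. The Claim now follows from $f^jH=Hf_0^jk_j$.

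**Claim 2.** *If $\operatorname{dep}w=at$ with $a$ fixed, then $\operatorname{dep}\varrho\Theta(w)\asymp_a t$. The lower constant tends to infinity with $a$.*

Let $G=\operatorname{dep}\varrho$, and let $M(a)$ be the maximum of $G$ on $\Theta(\partial\mathbb D_{at})$. The map $\varrho\Theta$ sends radii near geodesics. So increasing $a$ by a large factor increases $G$ by a large factor along each radius. In particular, we can arrange that $M(a_2)\ge2M(a_1)$.

The Green function $G_1$ of $V_1$ with pole at $0$ satisfies $G_1\ge G-M(a_1)$. Let $x$ be a point where $M(a_2)$ is attained. Since $f^j$ maps $V_1$ into $V$,
$$G(f^jx)\ge G_1(x)\ge M(a_2)/2\qquad(j\le q).$$
By Claim 1, every point of $\Theta(\partial\mathbb D_{a_2t})$ is at bounded hyperbolic distance in $V$ from some $f^jx$. Hence $G\asymp M(a_2)$ on this curve.

The curve and $\partial V$ bound an annulus of modulus $\asymp t$, so $M(a_2)\asymp t$. Other values of $a$ follow from the quasi-isometry property.

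**Claim 3.** *There is a holomorphic function $\tilde\varphi$ on $V_1$ such that $|\tilde\varphi/\varrho|=e^{O(t)}$, and $\tilde\varphi\circ f=\lambda\tilde\varphi e^{O(t^2)}$ where $G\ge Ct$. Moreover, for some real $\gamma$,*
$$\Delta(w):=\log\frac{\tilde\varphi\Theta(w)}{w}=i\gamma+O(t)\qquad\text{when }a_3t\le\operatorname{dep}w\le(a_3+1)t.$$

Let $b_j=\log(\varrho f^j/\lambda^j\varrho)$ on $V_1$, with $b_j(0)=0$. By Claims 1 and 2, $\operatorname{Re}b_j=O(t)$ on $\partial V_1$, and hence on $V_1$. Since $\lambda_0^q=e^{-2\pi t}$, the map $f^q$ moves points of $\partial V_1$ a bounded distance in $V$. This gives $b_q=O(t)$. Define
$$\tilde\varphi=\varrho\exp\Big(\frac1q\sum_{j<q}b_j\Big).$$
From $b_{j+1}=b_1+b_j\circ f$ we get $\tilde\varphi f=\lambda\tilde\varphi e^{b_q/q}$.

By Lemma 2.1, $\tilde\varphi\varrho^{-1}$ is univalent with bounded derivative at depth at least $Ct$. So near the stated annulus, $\operatorname{Re}\Delta=O(t)$, and $\Delta$ oscillates by $O(t)$ on sets of bounded hyperbolic diameter. We also have $e^{\Delta(w_j)}=e^{\Delta(w)+O(t)}$, and the points $w_j$ are $O(t)$-dense along the annulus. The Claim follows.

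The function $\tilde\varphi$ need not be holomorphic in $\theta$. We correct this by Bers' simultaneous uniformization.

**Claim 4.** *There is a function $\varphi$, holomorphic in $(\theta,z)$, with $\varphi=\tilde\varphi\,e^{-i\gamma+O(t)}$ where $\operatorname{dep}\tilde\varphi\ge a_4t$.*

Let $W$ be the quasiconformal map of $\mathbb C$ that has the Beltrami coefficient of $\Theta$ on $\mathbb D$ and is conformal outside. Normalize it by $W(0)=0$ and $W(w)/w\to1$ at $\infty$. Then $B=W\Theta^{-1}$ is univalent on $V$. It is continuous in $(\theta,z)$ and holomorphic along each leaf $\theta\mapsto\Theta(w)$, so it is holomorphic in $(\theta,z)$. Put $\chi=\log(B/\tilde\varphi)$.

Take a cutoff $\chi_0$ with gradient $O(1/t)$ that equals $1$ at depth $\ge(a_3+1)t$ and $0$ at depth $\le a_3t$. Regard
$$U=\log(W(w)/w)-\chi_0(w)(\Delta(w)-i\gamma),\qquad U(\infty)=0,$$
as a function of $W$ on the sphere. It is holomorphic off the collar $\mathcal A=\{0\le\operatorname{dep}w\le(a_3+1)t\}$. On the inner side of $\mathcal A$ it equals $\chi+i\gamma$.

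On $\mathcal A$ we have $U=\log W-\Phi$, where $\Phi=\log w+\chi_0(\Delta-i\gamma)$. The Dirichlet integral of $\Phi$ over $\mathcal A$ is $O(t)$. This follows from Claim 3, and from the fact that $\log\tilde\varphi\Theta$ is quasiconformal with image of area $O(t)$ on the part of $\mathcal A$ where $\chi_0\ne0$. By quasi-invariance the same bound holds in the variable $W$, so
$$\int|\partial U|^2=\int|\bar\partial U|^2=O(t).$$
On $W(\mathcal A)$ we have $1/W=\partial U+\partial\Phi$, so the $L^2$ norm of $1/W$ there is $O(\sqrt t)$. The Cauchy–Pompeiu formula then gives $U(0)=O(t)$. Thus $\chi(0)=-i\gamma+O(t)$, and $\chi$ has Dirichlet integral $O(t)$ on the inner side of the collar.

Define
$$\varphi=B\exp\Big(\frac1q\sum_{j<q}\log\frac{Bf^j}{\lambda^jB}\Big),$$
where the logarithms vanish at $0$. By Claim 3, $\log(\varphi/\tilde\varphi)=\frac1q\sum_{j<q}\chi\circ f^j+O(t)$.

Work in the coordinate $\tilde\varphi$, and take a point of depth $a_4t$. Its first $q$ iterates lie within $O(t)$ of $q$ equally spaced points on its circle. Near each of these points, the oscillation of $\chi$ is bounded by the square root of its Dirichlet integral over a disk of radius $O(t)$. The disks have bounded overlap. By Cauchy–Schwarz, the orbit average of $\chi$ differs from the circle average $\chi(0)$ by $O(q^{-1/2}t^{1/2})=O(t)$. The maximum principle proves the Claim.

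By Lemma 2.1, $\psi_\theta(w)=\varphi^{-1}(e^{-a_5t}w)$ is univalent on $\mathbb D$. It is holomorphic in $\theta$ and satisfies (C1).

**Claim 5.** *Property (C2) holds.*

First consider $f_0$. The image under $\psi_0$ of $\{\pi t<\operatorname{dep}w<8\pi t,\ |\arg w|<\pi t\}$ contains no critical value of $f_0^{q-1}$. On it, a univalent inverse branch of $f_0^{q-1}$ sends $z_q,z_{2q},z_{3q}$ to $z_1,z_{q+1},z_{2q+1}$. By Koebe, the mutual distances of the last three points are comparable. Since $z_{j+1}-z_1=(z_j-z_0)^2$,
$$|z_q-z_0|^2\asymp|z_q-z_{2q}|\,|z_q+z_{2q}-2z_0|\lesssim|z_q-z_{2q}|\,|z_q-z_0|.$$
Hence $|z_q-z_0|\lesssim|z_q-z_{2q}|$.

Let $I=\Theta([e^{-(a_6+1)t},e^{-a_6t}])$. By Koebe and the quasisymmetry of $H$, the distance from $z_0(\theta)$ to $I$ is $O(\operatorname{diam}I)$. By Claim 2, $\psi_\theta^{-1}(I)$ has depth $\asymp t$ and diameter $O(t)$. This gives (C2).

Finally, let $\theta=p/q$ and $V^+=\Theta(\mathbb D_{2\pi t})$. The map $h=H^q\psi_0\lambda_0^{-q}\Theta^{-1}$ is a univalent inverse branch of $f^q$ on $V^+$ that fixes $0$. It sends $z_{2q}$ to $z_q$, which lies on $\partial V^+$.

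Suppose that $q\eta_q\to0$ on $\mathbb D_{at}$ along a sequence of fractions. Take $a_6$ large in terms of $a$. The arc $I$ has definite hyperbolic size in $V^+$ and lies at bounded distance from $z_{2q}$. The map $f^q$ moves its points a hyperbolic distance tending to $0$.

Uniformize $V^+$ at $z_{2q}$, and rescale the plane so that $\operatorname{dist}(z_{2q},\partial V^+)=1$. The maps $h$ and the inclusions $V^+\to\mathbb C$ form normal families. Their limits agree on a continuum, hence everywhere. This contradicts $|h(z_{2q})-z_{2q}|\ge1$. ∎

### 4.2. Uniqueness

**Proposition 4.3.** *Let $\theta$ be real, and let $\psi,\tilde\psi$ be charts whose levels have comparable denominators, $q$ being one of them. Then $\psi^{-1}\tilde\psi(w)=we^{i\gamma+O(t)}$ on $\mathbb D_{Ct}$ for some real $\gamma$.*

*Proof.* After enlarging $A$, both charts satisfy (C1) up to the larger denominator. Fix a large $a$, and then a much larger $L$. We claim that $\tilde\psi(\mathbb D_{Lt})\subset\psi(\mathbb D_{at})$.

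If not, there is $x=\psi(w)=\tilde\psi(\tilde w)$ with $\operatorname{dep}w=at$ and $\operatorname{dep}\tilde w>Lt$. Replace $x$ by an iterate so that $|w-w_*|=O(t)$. This changes both depths by $O(t)$. Choose an iterate $f^k$ within the range of (C1) that moves $w$ by a distance $\asymp t$. By (C2) and Koebe,
$$|z_0-x|\lesssim t|\psi'(w)|\lesssim|f^kx-x|\lesssim t|\tilde\psi'(\tilde w)|,$$
with constants independent of $L$. For large $L$, Koebe's theorem then puts $z_0$ in $\tilde\psi(\mathbb D_{Lt/2})$. But $f$ is injective on that set, a contradiction.

By symmetry and the Schwarz Lemma, $k=\log(\psi^{-1}\tilde\psi(w)/w)$ has real part $O(t)$ on $\mathbb D_{Ct}$. Consider a circle of depth $C't$ with $C'$ large. By Lemma 2.1, $k$ oscillates by $O(t)$ on disks of radius $O(t)$ along it. By (C1) for both charts, $e^k$ changes by a factor $e^{O(t)}$ along an orbit that is $O(t)$-dense in the circle. So $k$ is constant up to $O(t)$ on the circle, and hence inside it. ∎

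## 5. Near-parabolic levels

Here we put $f$ into normal form near $p/q$. We then construct the chart of the next level by an explicit formula.

### 5.1. The normal form

Write $\alpha=q^2(\theta-p/q)$, $\zeta=w^q$ and $E=2\pi i\alpha+q^2\eta_1$.

**Proposition 5.1.** *The holomorphic family of charts can be chosen so that, for small $|\alpha|$ and $w\in\mathbb D_{At}$,*
$$E=2\pi i\alpha+b_1\zeta+b_2\zeta^2+O(|\alpha|^2+|\alpha\zeta|+|\zeta|^3),\qquad |b_1|\asymp1,\quad b_2=O(1).$$

*Proof.* Let $F=\psi^{-1}f\psi$. By *averaging* a chart we mean passing to the coordinate $w\exp(\frac1q\sum_{j<q}\eta_j)$ and rescaling by a factor $e^{O(t)}$. By Lemma 2.1, this gives a new holomorphic family of charts. As a function of the old coordinate, its one-step error is
$$\eta_q/q=\frac1q\sum_{j<q}\eta_1\circ F^j=O(t^2).$$
So $E$ is bounded after averaging.

Let $\mathcal I=(\alpha,w^q)$ be the ideal in $\mathbb C\{\alpha,w\}$, and let $\mathcal N\subset\mathcal I$ consist of the series in $\alpha$ and $w^q$ only.

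**Claim 1.** *After $k$ averagings, $\eta_1\in\mathcal N+\mathcal I^k$.*

For $k=1$, this is the fact that $F^q(w)=w+O(w^{q+1})$ at $\alpha=0$. Suppose that $\eta_1=n+r$ with $n\in\mathcal N$ and $r\in\mathcal I^k$. Then $F^j(w)=\omega^jwe^{n_j+r_j}$, where $\omega=e^{2\pi ip/q}$, $n_j\in\mathcal N$ and $r_j\in\mathcal I^k$.

A substitution $w\mapsto we^u$ with $u\in\mathcal I$ changes an element of $\mathcal I^m$ by an element of $u\,\mathcal I^m$. So modulo $\mathcal I^{k+1}$,
$$n\circ F^j\equiv n(we^{n_j})\in\mathcal N,\qquad \sum_{j<q}r\circ F^j\equiv\sum_{j<q}r(\omega^jw)\in\mathcal N.$$
The change to the new coordinate has the form $w\mapsto we^{n'+r'}$ with $n'\in\mathcal N$ and $r'\in\mathcal I^k$. It therefore preserves $\mathcal N+\mathcal I^{k+1}$, and the Claim follows.

For $k\ge3$, the Claim, the boundedness of $E$ and the Schwarz Lemma give
$$E=2\pi i\alpha+\sum_{0<i<k}b_i\zeta^i+O_k(|\zeta|^k+|\alpha\zeta|+|\alpha|^2),\qquad b_i=O_k(1).\tag{5.1}$$

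**Claim 2.** *For a suitable fixed $k$, we have $\max_i|b_i|\gtrsim1$.*

At $\alpha=0$, let $M(a)$ be the maximum of $q|\eta_q|$ on $\partial\mathbb D_{at}$. Its logarithm is convex in $a$. In the original chart, Theorem 4.2 therefore gives $M(a)\gtrsim e^{-C_0a}$ for all large $a$, with a universal $C_0$.

Averaging shifts depths by $O(t)$ and changes $|\eta_q|$ by a bounded factor. So $M(a)\gtrsim_k e^{-C_0a}$ after $k$ averagings. On the other hand, (5.1) gives $M(a)\lesssim_k\max|b_i|+e^{-ka}$. Take $k>\max(C_0,3)$, and then take $a$ large.

**Claim 3.** *$|b_1|\gtrsim1$.*

Otherwise, along some sequence of fractions all $b_i$ converge, and the first non-zero limit $b$ has index $m\ge2$. Take $2\pi i\alpha=\delta>0$ small, and then go far along the sequence. In the region $|\zeta|=O(\delta^{1/m})$, formula (5.1) gives
$$q\log\frac{F^q(w)}{w}=\frac1q\sum_{j<q}E\circ F^j=\delta+b\zeta^m+o(\delta).$$
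By Rouché's theorem, $F^q$ has a fixed point near each of the $mq$ solutions of $bw^{mq}=-\delta$. Each has multiplier $1-m\delta+o(\delta)$. So $f^q$ has more than $q$ attracting fixed points, and $f$ has two attracting cycles. This is impossible. ∎

### 5.2. The next chart

From now on $\theta$ is real and irrational. The *lattice coordinate* of a chart is $\sigma=-q\log w+\mathrm{const}$, where the constant is bounded. We write $s=\operatorname{Re}\sigma$ and $\Xi(\sigma)=\psi(w)$, so $\Xi$ has period $2\pi iq$.

Let $p/q$ and $p'/q'$ be consecutive convergents of $\theta$, with $q'/q$ large. Write $2\pi i\alpha=\iota\beta$, where $\iota=\pm i$ and $\beta>0$. Then $\pi<\beta q'/q<2\pi$. Choose the constant so that $b_1\zeta=\iota e^{-\sigma}$. The map $f$ then acts by $\sigma\mapsto\sigma-2\pi ip-E/q$, where
$$E=\iota Q+be^{-2\sigma}+O(\beta^2+\beta e^{-s}+e^{-3s}),\qquad Q=\beta+e^{-\sigma},\quad b=O(1).$$

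With $\kappa=(b+1/(2q))/\iota$, define the approximate Fatou coordinate (compare [Sh00])
$$\tau=\frac\sigma\beta+\Big(\frac1\beta+\kappa\Big)\operatorname{Log}Q,\qquad \frac{d\tau}{d\sigma}=\frac{1-\kappa e^{-\sigma}}{Q}.\tag{5.2}$$
We also use $u=(\sigma+\operatorname{Log}Q)/\beta$. It satisfies $e^{\beta u}=1+\beta e^\sigma$ and $\tau=u+\kappa\operatorname{Log}Q$.

**Proposition 5.2.** *There is $C_1$ such that, for $q'/q$ large, $\tau(\sigma)$ has a univalent inverse $Y$ on $\operatorname{Re}\tau>C_1$ with the following properties.*

1. *$Y(\tau+2\pi i/\beta)=Y(\tau)+2\pi i$ and $\operatorname{Im}Y(\tau)=\beta\operatorname{Im}\tau+O(1)$. On the image of $Y$, we have $|Q|\asymp\beta+e^{-s}$.*
2. *In the coordinate $w'=e^{-\beta(\tau-C_1)/q}$, the map $\Xi\circ Y$ is a chart of level $p'/q'$.*

*Proof.* In terms of $u$, we have $Q=\beta/(1-e^{-\beta u})$ and $\sigma=\beta u-\operatorname{Log}Q$. These are defined off the half-lines $2\pi ik/\beta+(-\infty,0]$, $k\in\mathbb Z$. Given $\tau$, let
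$$d=\min\{1/\beta,\ \operatorname{dist}(\tau,2\pi i\mathbb Z/\beta)\}\ge C_1.$$
The disk $|u-\tau|\le d/2$ misses the half-lines. On it, $|Q|\asymp1/d$ and $e^{-s}\lesssim1/d$.

Since $\kappa\operatorname{Log}Q=O(\log d)$, Rouché's theorem gives a unique $u$ in this disk with $u+\kappa\operatorname{Log}Q=\tau$. This defines $Y$, and (1) follows. As $Y(\tau)-\beta\tau$ is periodic and bounded, $\Xi\circ Y$ is a univalent function of $w'\in\mathbb D$.

The second and third derivatives of $\tau(\sigma)$ are $(1+\kappa\beta)e^{-\sigma}/Q^2$ and $O(e^{-s}/|Q|^2)$. Also $E/Q=\iota+be^{-\sigma}+O(\beta+e^{-2s})$. So by Taylor's formula,
$$\tau(\sigma-E/q)-\tau(\sigma)=-\frac1q\Big(\iota+\big(b-\iota\kappa+\tfrac1{2q}\big)e^{-\sigma}+O(\beta+e^{-2s})\Big)=-\frac\iota q\big(1+O(\beta+d^{-2})\big).$$
The main term, together with the translation of $\sigma$ by $-2\pi ip$, multiplies $w'$ by $\lambda$.

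During $q'\asymp q/\beta$ iterates, $\operatorname{Im}\tau$ moves monotonically modulo $2\pi/\beta$, with steps $\asymp1/q$. It makes a bounded number of turns. The accumulated error in $\tau$ is therefore
$$O\Big(1+\int_{\mathbb R}\frac{dv}{\max(C_1,|v|)^2}\Big)=O(1).$$
In particular, an orbit that starts with $\operatorname{Re}\tau$ large enough stays in the domain. This proves (C1).

Finally, $Y(2C_1)=O(1)$ and $|Y'(2C_1)|\asymp1$. Some translate of $Y(2C_1)$ by $2\pi i\mathbb Z$ lies within $O(1)$ of the lattice coordinate of $w_*$. So (C2) is inherited from $\psi$ by Koebe. ∎

## 6. The tower of charts along a hedgehog

In this section we show that a hedgehog lies deep inside all charts of high level. We then estimate how two points of one hair separate.

### 6.1. Transitions

Let $p_n/q_n$ be the convergents of $\theta$, and put $\Lambda_n=q_{n+1}/q_n$. Let $\Xi_n$ be the chart of level $p_n/q_n$ from Proposition 5.1, in its lattice coordinate $\sigma_n$. Write $s_n=\operatorname{Re}\sigma_n$. The *scale* at a point $x$ is $\varepsilon_n(x)=|\Xi_n'(\sigma_n(x))|$.

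Fix a large threshold $\mathbf M$. Call $n$ *bounded* if $\Lambda_n\le\mathbf M$, and *near-parabolic* otherwise. By Propositions 4.3 and 5.2, $\Xi_{n+1}=\Xi_n\circ Y_n$ on a half-plane $\operatorname{Re}\sigma>C$, where
$$Y_n(\sigma)=\begin{cases}(\sigma+i\gamma_n+e_n(\sigma))/\Lambda_n,& n\text{ bounded},\\[2pt] Y\big((\sigma+i\gamma_n+e_n(\sigma))/\nu_n\big),& n\text{ near-parabolic}.\end{cases}\tag{6.1}$$
Here $\gamma_n$ is real and $\nu_n=\beta\Lambda_n\asymp1$. The function $e_n$ is holomorphic and uniformly bounded, so $e_n'(\sigma)=O(1/\operatorname{Re}\sigma)$. In both cases,
$$\frac{\operatorname{Im}\sigma_n}{q_n}=\frac{\operatorname{Im}\sigma_{n+1}+\gamma_n}{q_{n+1}}+O\Big(\frac1{q_n}\Big).\tag{6.2}$$

At a bounded level, $|Y_n'|$ is close to $1/\Lambda_n$. At a near-parabolic level, $|Y_n'|\asymp\beta+e^{-s_n}$ is small. Since $\Lambda_n\Lambda_{n+1}\ge2$, we get
$$|Y_n'|\le1.1,\qquad|(Y_n\circ Y_{n+1})'|\le2/3\tag{6.3}$$
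wherever the depths involved exceed a large constant $s_*$.

**Lemma 6.1.** *Points with $s_n\ge s_*$ stay in $\{|z|\le3\}$ for $q_n$ iterates. If $K$ is a hedgehog, then it lies in the $n$-th chart for all large $n$. Moreover, $s_n\to\infty$ uniformly on $K\setminus\{0\}$, and $\varepsilon_n\to0$ uniformly and exponentially there.*

*Proof.* The set $\psi(\mathbb D_{11At})$ misses $z_0$. So $\psi'(0)=O(1)$, and $\psi=O(q^2)$ on $\mathbb D_t$. An orbit that leaves $\{|z|\le3\}$ then grows at least like $2^j$. Applying (C1) twice proves the first assertion.

Let $\rho_n$ be the scale at the point $\psi(w_*)$ of (C2). We claim that $\rho_n\to0$. If not, take a large lattice disk, with depth at least $s_*$, at bounded distance from that point. Along a subsequence, the charts converge on these disks to a univalent map. The image has bounded orbits, so it lies in a bounded Fatou component.

By (C1) there are times $k_n$ with $\lambda^{k_n}\to1$ such that $f^{k_n}$ moves the center of the disk by a definite amount, within the concentric disk of half the radius. The component is therefore periodic, so it is $Z$. But $f^{k_n}\to\mathrm{id}$ on $Z$, a contradiction.

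Fix a large $a$, and suppose that $K$ meets the curve $s_n=a$. By invariance and (C1), $K$ contains a point at bounded lattice distance from $\psi(w_*)$. Then $\operatorname{dist}(z_0,K)\lesssim_a\rho_n$, which fails for large $n$. Since $K$ is connected and contains $0$, we get $s_n>a$ on $K$. The decay of $\varepsilon_n$ follows from (6.3). ∎

### 6.2. Pairs of points

Call $y,\hat y$ *aligned* at the levels $n_0\le m\le n$ if, at each of these levels, both points have depth at least $s_*$, and
$$\operatorname{Im}\sigma_m(y)-\operatorname{Im}\sigma_m(\hat y)=O(1)\pmod{2\pi q_m}.$$
By (6.2), the last condition at level $n$ implies it at all lower levels, with a uniform bound. Put $D_m=s_m(y)-s_m(\hat y)$ and $\varepsilon_m=\varepsilon_m(y)$.

**Lemma 6.2.** *There is $D_*$ with the following property. If $y,\hat y$ are aligned and $D_{n_0}\ge D_*$, then $D_m$ grows at a uniform exponential rate. Each step from $m$ to $m+1$ has one of two types.*

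- **(I)** *$\varepsilon_{m+1}D_{m+1}\ge\varepsilon_mD_m\big(1-O(D_m^{-1/2})\big)$.*
- **(II)** *$\varepsilon_{m+1}\lesssim e^{-\sqrt{D_m}}\varepsilon_m$, $\ \varepsilon_{m+1}D_{m+1}\gtrsim\varepsilon_m$, and $\operatorname{dist}(\operatorname{Im}\sigma_m(y),2\pi\mathbb Z)\lesssim e^{-\sqrt{D_m}/2}$.*

*If $m$ is near-parabolic, then also*
$$\frac{d\tau}{d\sigma}(\sigma_m(y)+h)=\frac{1+O(e^{-\sqrt{D_m}/2})}{\beta+e^{-s_m(y)-h}}\qquad\text{for }|h|\le1.\tag{6.4}$$

*Proof.* At a bounded level, (6.1) gives $D_{m+1}=\Lambda_mD_m+O(1)$ and $\varepsilon_m/\varepsilon_{m+1}=\Lambda_m(1+O(1/D_{m+1}))$. This is type (I).

At a near-parabolic level, drop the index $m$ and mark the coordinates of $\hat y$ with a hat. Put $\Omega=1/(\beta+e^{-s})$. At both points, $\operatorname{Log}Q=O(\log\Omega)$. By (6.1),
$$\operatorname{Im}(\tau-\hat\tau)=O(1),\qquad D_{m+1}=\nu\operatorname{Re}(\tau-\hat\tau)+O(1).$$

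*Case 1: $\beta e^{\hat s}\ge e^{-\sqrt D}$.* Then $\beta e^s\ge e^{D-\sqrt D}$, so (6.4) follows from (5.2). Moreover,
$$\beta\operatorname{Re}u=\log(\beta e^s)+O(e^{-D/2}),\qquad \beta\operatorname{Re}\hat u\le\log(\beta e^{\hat s})+\sqrt D+1.$$
Hence $D_{m+1}\ge(\nu/\beta)(D-O(\sqrt D))$, while $\varepsilon_m/\varepsilon_{m+1}=(\nu/\beta)(1+O(1/D))$. This is type (I).

*Case 2: $\beta e^{\hat s}<e^{-\sqrt D}$.* Put $\delta=e^{-\sqrt D/2}$. Then $\Omega\ge e^{\sqrt D}/2$ and $e^{\hat s}+\log\Omega\lesssim\delta\Omega$.

Translate $\sigma$ and $\hat\sigma$ by a common multiple of $2\pi i$ so that $|\hat u|\le2e^{\hat s}$. Alignment gives $|\operatorname{Im}u|\lesssim\delta\Omega$, and $\operatorname{Re}\tau>0$ gives $\operatorname{Re}u\ge-O(\delta\Omega)$. So the distance from $\beta e^\sigma=e^{\beta u}-1$ to the positive real axis is
$$O\big(\delta\beta\Omega(1+\beta e^s)\big)=O(\delta\beta e^s).$$
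Thus $\operatorname{Im}\sigma$ is within $O(\delta)$ of $2\pi\mathbb Z$, and (6.4) follows. Furthermore,
$$\operatorname{Re}u=\beta^{-1}\log(1+\beta e^s)+O(\delta\Omega)\ge\Omega-O(\delta\Omega).$$
Hence $D_{m+1}\gtrsim\Omega\asymp\varepsilon_m/\varepsilon_{m+1}$. This is type (II).

A step of type (II) gives $D_{m+1}\gtrsim e^{\sqrt{D_m}}$. Together with (6.3), the two types give $D_{m+1}\ge0.8D_m$ and $D_{m+2}\ge1.3D_m$ when $D_*$ is large. This closes the induction. ∎

**Corollary 6.3.** *In the setting of Lemma 6.2, for every $N$ there is $C_N$, depending only on $N$ and on a lower bound for $\varepsilon_{n_0}$, such that*
$$e^{-\sqrt{D_m}}\le C_N\,\varepsilon_m^N,\qquad \varepsilon_m^{1/2}\le C_N(\varepsilon_mD_m)^N.$$

*Proof.* Both types give $\varepsilon_m/\varepsilon_{m+1}\lesssim D_{m+1}$. By the exponential growth of $D_m$,
$$\log(\varepsilon_{n_0}/\varepsilon_m)=O\big((\log D_m)^2\big),$$
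which proves the first inequality.

Along any run of steps of type (I), the product $\varepsilon_mD_m$ drops by at most a bounded factor. So if no step before $m$ has type (II), then $\varepsilon_mD_m\gtrsim\varepsilon_{n_0}$, and we are done. Otherwise let $k<m$ be the last such step. Then $\varepsilon_mD_m\gtrsim\varepsilon_k$, while $\varepsilon_m\lesssim e^{-\sqrt{D_k}}\lesssim_N\varepsilon_k^{2N}$. ∎

## 7. Proofs of the main theorems

We first bound the derivatives of the curves that approximate a hair. We then pass to the limit and deduce the applications.

### 7.1. Radial lines

A *radial line* of level $n$ is a curve on which $\operatorname{Im}\sigma_n$ is constant.

**Proposition 7.1.** *Let $y,\hat y$ be aligned at the levels from $n_0$ to $n$, with $D_{n_0}\ge D_*$. Let $\Gamma$ be the radial line of level $n$ through $y$, parametrized by arclength.*

1. *Each derivative of $\Gamma$ at $y$ is bounded independently of $n$. The bound depends only on the order, on $n_0$, and on lower bounds for $|y|$ and $\varepsilon_{n_0}(y)$.*
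2. *If $D_*$ and $n_0$ are large, then at $y$ the curve $\Gamma$ makes a small angle with the radial line of level $n_0$.*

*Proof.* Let $R_m$ be the anti-holomorphic reflection in the radial line of level $m$ through $y$. The map $\Xi_m$ is univalent on the disk of radius $\min(s_m/2,q_m)$ about $\sigma_m(y)$. If $s_m/2>q_m$, then $\varepsilon_mq_m\asymp|y|$. So by Koebe, $R_m$ is defined on a disk about $y$ of radius
$$r_m\asymp\varepsilon_m\min(s_m,q_m)\gtrsim\min(\varepsilon_mD_m,|y|).$$

If $m$ is near-parabolic, let $R_m^+$ be the reflection in the curve $\operatorname{Im}\tau=\mathrm{const}$ through $y$. If $m$ is bounded, let $R_m^+=R_m$. Since $e_m$ is bounded, (6.1) gives
$$|R_{m+1}-R_m^+|\lesssim\varepsilon_{m+1}\quad\text{on a disk of radius}\asymp r_{m+1}.$$

At a near-parabolic level, (6.4) shows that, up to a relative error $O(e^{-\sqrt{D_m}/2})$, the increment of $\tau$ equals
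$$\int_0^h\frac{dv}{\beta+e^{-s_m-v}}.$$
This function has bounded distortion on $|h|\le1$ and commutes with complex conjugation. Therefore
$$|R_m^+-R_m|\lesssim\varepsilon_me^{-\sqrt{D_m}/2}\quad\text{on a disk of radius}\asymp\varepsilon_m.$$

By Cauchy's estimates, the $N$-th derivative of $R_n-R_{n_0}$ at $y$ is at most a constant times
$$\sum_m\Big(\varepsilon_{m+1}r_{m+1}^{-N}+\varepsilon_m^{1-N}e^{-\sqrt{D_m}/2}\Big).$$
By Corollary 6.3, each term is $O_N(\varepsilon_m^{1/2})$, and these bounds are summable by (6.3). For $N=1$ the sum is $O(1/D_*+1/q_{n_0})$, which proves (2).

Finally, $S=\overline{R_n}$ is holomorphic and $\overline\Gamma=S(\Gamma)$. Hence $(\Gamma')^{-2}=S'(\Gamma)$ and $\Gamma''=-\frac12S''(\Gamma)(\Gamma')^4$. So every derivative of $\Gamma$ is a polynomial in $\Gamma'$ and the derivatives of $S$. This proves (1). ∎

### 7.2. Proof of Theorem A

Take $n_0$ so large that $K$ has depth much greater than $s_*$ at all levels $n\ge n_0$. By (6.2), after adding suitable constants, the functions $-\operatorname{Im}\sigma_n/(2\pi q_n)$ converge uniformly on $K\setminus\{0\}$, with error $O(1/q_n)$. The limit $\vartheta$ is continuous, and (C1) gives $\vartheta\circ f=\vartheta+\theta$.

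Let $I$ be a non-empty fiber together with $0$. It is compact, and any two of its non-zero points are aligned at all levels $n\ge n_0$.

**Claim 1.** *The set $I$ carries a strict total order that is open in $I\times I$.*

For distinct non-zero $x,\hat x\in I$, we have $|s_n(x)-s_n(\hat x)|\to\infty$. Otherwise $|x-\hat x|=O(\varepsilon_n)$ along a subsequence, which is impossible. By Lemma 6.2, the difference eventually has constant sign.

Write $x\prec\hat x$ if the difference tends to $+\infty$, and let $0$ be the least element. A difference of at least $D_*$ at one level $n\ge n_0$ already implies $x\prec\hat x$. So the order is open.

For $\hat x\in I\setminus\{0\}$, let $\Gamma_n$ be the radial segment of level $n$ from $\hat x$ to $0$.

**Claim 2.** *Every non-zero point of $\Gamma_n$ is aligned with $\hat x$ at the levels from $n_0$ to $n$. Every Hausdorff limit of the $\Gamma_n$ lies in $I$.*

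Since $K$ is connected, it meets every curve $s_n=s$ with $s\ge s_n(\hat x)$. By invariance, it is $O(1)$-dense along that curve. So each point of $\Gamma_n$ is at bounded lattice distance from a point of $K$.

By (6.3), the same holds at all levels from $n_0$ to $n$. The point is therefore deep at these levels, and (6.2) gives alignment. Its Euclidean distance to $K$ tends to zero, so limit points lie in $K$. They are aligned with $\hat x$ at every level, so they lie in $I$.

By Claim 2, $I$ is connected. A metric continuum with an open strict total order is an arc. This proves (1).

Now put $\hat s=s_{n_0}(\hat x)$. By Proposition 7.1 (2), $\Gamma_n$ is transversal to the curves $s_{n_0}=s$ for $s\ge\hat s+D_*$. So in the coordinate $\sigma_{n_0}$, this part of $\Gamma_n$ is a graph over $[\hat s+D_*,\infty)$. By Proposition 7.1 (1), all derivatives of these graphs are bounded on compact intervals, uniformly in $n$.

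A subsequence therefore converges to a $C^\infty$ graph, which lies in $I$. Together with $0$, this graph is an initial segment of the arc $I$. It contains every point of $I$ with $s_{n_0}\ge\hat s+2D_*$, because such a point precedes the outer end of the graph. We have shown:

> (∗) For all large $n_0$, the part of the hair of $\hat x$ where $s_{n_0}\ge s_{n_0}(\hat x)+2D_*$ is a $C^\infty$ graph over this half-line.

Given an interior point $x$ of $I$, take $\hat x\succ x$. Then take $n_0$ so large that $s_{n_0}(x)>s_{n_0}(\hat x)+2D_*$. By (∗), $I$ is smooth near $x$. ∎

### 7.3. Proof of Theorem B

Let $x\in K^\circ\cap J$, and pair it with a point $\hat x\succ x$. Infinitely many steps of this pair have type (II). Otherwise $\varepsilon_mD_m$ is bounded below, and a fixed disk about $x$ lies deep in all charts of high level. By Lemma 6.1, this disk has bounded orbits, which contradicts $x\in J$.

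The set $K^\circ\cap J$ is a countable union of sets $\mathcal E$ on which the level $n_0$ of Lemma 6.2 and a lower bound for $\varepsilon_{n_0}$ are fixed. Fix such a set and a number $\eta>0$. Choose $N$ with $\eta(N+1)\ge2$.

Tile one period of the $m$-th chart by lattice squares $T$ of side comparable to $1$, and keep those that meet $K$. Let $\varepsilon_T$ be the scale on $T$. The images of the squares have disjoint interiors and lie in a bounded set, so $\sum_T\varepsilon_T^2\lesssim1$.

Suppose that $x\in\mathcal E$ lies in $T$ and that its $m$-th step has type (II). By Lemma 6.2 and Corollary 6.3, $\sigma_m(x)$ is within $O(\varepsilon_T^N)$ of a line $\operatorname{Im}\sigma\in2\pi\mathbb Z$. So these points are covered by $O(\varepsilon_T^{-N})$ disks of radius $O(\varepsilon_T^{N+1})$. The sum of the $(1+\eta)$-th powers of the radii, over all $T$, is at most a constant times
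$$\sum_T\varepsilon_T^{1+\eta(N+1)}\lesssim\max_T\varepsilon_T.$$
This is summable in $m$ by Lemma 6.1. Every point of $\mathcal E$ is covered for infinitely many $m$, so $\mathcal E$ has zero $(1+\eta)$-dimensional measure.

In the Cremer case $K\subset J$, and $K^\circ$ contains an arc. So its dimension is exactly one. ∎

### 7.4. Proof of Theorem C

By (C1) and Lemma 6.1, $f^{q_n}\to\mathrm{id}$ on $K$. A recurrent point of a bounded Fatou component lies in $Z$, so $K\setminus Z\subset J$.

Pick a non-zero point $\hat x\in K\setminus\overline Z$ and a large $n_0$. Work in the coordinate $\sigma_{n_0}=s+iv$. Let $O$ be the set of points of $K$ at lattice distance less than $1$ from $\hat x$. Since $f^{q_n}\to\mathrm{id}$ and $\theta$ is irrational, $\vartheta(O)$ has no isolated points. So the compact set $\vartheta(\overline O)$ carries a non-atomic probability measure $\mu$.

By (∗), the corresponding hairs contain disjoint graphs over the interval $[s_{n_0}(\hat x)+3D_*,\,s_{n_0}(\hat x)+4D_*]$. Their union $\mathcal G$ is compact. It lies at bounded lattice distance from $\hat x$, so it misses $\overline Z$ when $n_0$ is large. Thus $\mathcal G\subset K^\circ\cap J$, and $\mathcal G$ has zero area by Theorem B.

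Let $m(s,v)$ be the $\mu$-measure of the set of graphs that pass below $(s,v)$. This function is continuous, non-decreasing in $v$, and locally constant off $\mathcal G$. Let $\chi_1(s)\ge0$ be a smooth bump supported in the interval. Let $\chi_2(v)$ be a smooth function that equals $0$ far below the graphs and $1$ far above them. For small $\eta>0$, the map
$$h(s,v)=\big(s,\ v+\eta\,\chi_1(s)\,(m(s,v)-\chi_2(v))\big)$$
is a homeomorphism that equals the identity outside a box. So it defines a homeomorphism of the dynamical plane.

Off $\mathcal G$, the map $h$ is smooth with bounded dilatation. It is not quasiconformal, because $m$ is singular on almost every vertical line through the box. By the Measurable Riemann Mapping Theorem, there is a quasiconformal map $g$ such that $g\circ h$ is conformal off $\mathcal G$. This composition is not Möbius, so $J$ is not removable. ∎
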